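\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Amp}{\operatorname{Amp}}

\begin{document}

\title{Type II Singularities of the K\"ahler--Ricci Flow along Threefold Flips and on Orbifold Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a K\"ahler--Ricci flow with surgeries which starts on a smooth projective threefold and develops a noncollapsed Type II singularity along a flipping curve. We also show that the Type I theorem for compact K\"ahler surfaces fails, in both the collapsed and the noncollapsed case, once a single orbifold point is allowed. For orbifold surfaces we give an explicit necessary condition for Type I blow-up in terms of the dual graph of the contracted fiber.
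\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M,\omega_0)$ be a compact K\"ahler manifold or orbifold, and suppose that the solution of
\[
\frac{\partial}{\partial t}\omega(t)=-\Ric(\omega(t)),\qquad \omega(0)=\omega_0,
\]
has finite maximal existence time $T$. The singularity is of Type I if
\begin{equation}\label{eq:typeI}
\sup_M|\Rm(\omega(t))|\le \frac{C}{T-t}\qquad\text{for all }t\in[0,T),
\end{equation}
and of Type II otherwise. Under \eqref{eq:typeI}, parabolic blow-ups converge smoothly to shrinking solitons \cite{Naber,EMT}.

Song conjectured that \eqref{eq:typeI} always holds on smooth K\"ahler surfaces, and speculated that on manifolds of any dimension it holds for generic initial classes \cite{Song}. The surface case is now a theorem. Conlon--Hallgren--Ma proved it for noncollapsed singularities \cite{CHM}. The remaining collapsed case is due to Xu--Zhang \cite{XZ} and, independently, Cifarelli--Conlon--Hallgren--Zhang \cite{CCHZ}. On manifolds of any dimension, Jian--Song proved the Type I bound for the scalar curvature \cite{JS}. The full curvature can blow up faster on Fano manifolds \cite{LTZ,MT}, where the whole manifold shrinks to a point. For birational contractions, the flows which have been described in detail are of Type I; see \cite{CHL}.

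In the analytic minimal model program of Song--Tian \cite{ST}, a threefold may become singular after the first surgery, and no threefold flip occurs while the variety is smooth \cite{KM}. As long as the variety has only quotient singularities, the flow is a smooth orbifold flow, so \eqref{eq:typeI} is still meaningful. This raises the following question.

\begin{question}\label{q}
Are the birational surgeries of the K\"ahler--Ricci flow of Type I, as long as the variety is an orbifold? Does the Type I theorem for surfaces extend to orbifolds?
\end{question}

Both answers are negative. Write $\TT=(S^1)^2$.

\begin{theorem}\label{main}
There are a smooth projective threefold with a holomorphic $\TT$-action and a nonempty open subset $\mathcal U$ of its ample cone with the following property. Let $\omega_0$ be any $\TT$-invariant K\"ahler metric such that $[\omega_0]/2\pi$ is a rational point of $\mathcal U$. After finitely many divisorial contractions, the Song--Tian flow from $\omega_0$ is a smooth orbifold flow on a projective threefold with one terminal cyclic quotient point. At its next singular time $T$ it contracts a single flipping curve, its volume has a positive limit, and
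\[
\limsup_{t\nearrow T}\,(T-t)\sup|\Rm(\omega(t))|=\infty .
\]
\end{theorem}

In dimension two no symmetry is needed.

\begin{theorem}\label{surfaces}
In each of the following two cases there are a projective surface with exactly one quotient singularity and a nonempty open set of K\"ahler classes, such that every K\"ahler--Ricci flow starting in one of these classes has a Type II singularity:
\begin{enumerate}
\item the flow is noncollapsed and contracts an irreducible curve to a smooth point;
\item the flow collapses a fibration over $\PP^1$ with irreducible fibers.
\end{enumerate}
\end{theorem}

Theorem \ref{surfaces} follows from a general obstruction. Let $M$ be a projective surface with quotient singularities, let $\pi:M\to Y$ be the contraction defined by the limiting class, and let $F$ be a one-dimensional fiber. On the minimal resolution $\rho:\widetilde M\to M$, the curve $\rho^{-1}(F)$ is a tree of smooth rational curves $F_v$. Let $G$ be its dual graph, and set
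\[
b_v=-F_v^2,\qquad d_v=-K_M\cdot\rho_*F_v .
\]
A \emph{branch vertex} is a vertex with at least three neighbors. Suppose $G$ has exactly one, labeled $0$. Let $A_0$ be the log discrepancy of $F_0$ over $M$, so that $A_0=1$ if $F_0$ is not exceptional. Number the vertices of each branch $1,\dots,l$, starting next to $0$, and put
\begin{equation}\label{eq:recursion}
t_0=0,\quad t_1=1,\quad t_j^+=t_{j+1}=b_jt_j-t_{j-1},\quad x_j=\sum_{i=1}^jt_id_i .
\end{equation}
Summing over the vertices of all branches, define for $c>0$
\begin{equation}\label{eq:WG}
W_G(c)=e^{cA_0}\left[\frac{d_0}{c}+\frac1{c^2}\Big(b_0-\sum_{v\ne0}\frac{e^{-cx_v}}{t_vt_v^+}\Big)\right].
\end{equation}

\begin{theorem}\label{obstruction}
Suppose that the flow on $M$ satisfies \eqref{eq:class} below and is of Type I. Let $F$ be a one-dimensional fiber containing a singular point with local group $\Gamma$. Then $G$ has at most one branch vertex. If it has one, then
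\begin{equation}\label{eq:obstruction}
\inf_{c>0}W_G(c)\le \frac{e^2}{|\Gamma|}.
\end{equation}
\end{theorem}

These results stop short of a full description. The condition in Theorem \ref{obstruction} is only shown to be necessary, and we do not determine the Type II rates or tangent flows. Theorem \ref{main} is proved only for invariant initial metrics. It concerns a later singular time, so it does not contradict the conjecture for contractions of smooth varieties stated in \cite[Conjecture 1.1]{CHL}.

\paragraph{Outline of the proof.}
As in \cite{LTZ,MT}, we show that no soliton can serve as a Type I limit. A Type I blow-up at an orbifold point is a shrinker of Gaussian density at most $1/|\Gamma|$. We then show that the contracted curves force the soliton field to lie in a small explicit torus, and compute the density by localization. In our examples it exceeds $1/|\Gamma|$ for every admissible field. With two branch vertices there is no admissible field at all.

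This comparison is a parabolic version of the Bishop obstruction for Sasaki--Einstein metrics \cite{GMSY}. Computing the density by localization goes back to Conlon--Deruelle--Sun \cite{CDS}, and its algebraic form is the weighted volume of Sun--Zhang \cite{SZ}. We take the deformation of rational curves from the limit back to the flow from \cite{CCD,XZ}. Orbifold shrinker surfaces were recently studied by Wang \cite{W1,W2}, who computes the soliton field of a circle action from intersection numbers and isotropy weights. Formula \eqref{eq:WG} is a computation of the same kind.

\section{Preliminaries}

All orbifolds are connected and have isolated singular points, and $n$ is the complex dimension. We write $g=\omega(\cdot,J\cdot)$, so that $\partial_tg=-\Ric_g$. The quantities $\Delta$, $R$ and $|\partial f|^2$ are one half of the Riemannian Laplacian, scalar curvature and $|\nabla f|^2$.

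\subsection{Contractions and K\"ahler classes}

We consider flows on a projective orbifold $M$ with
\begin{equation}\label{eq:class}
[\omega_0]-2\pi Tc_1(M)=\pi^*[\omega_Y].
\end{equation}
Here $\pi:M\to Y$ is a surjective morphism with connected fibers onto a normal projective variety of positive dimension, and $\omega_Y$ is the restriction of a K\"ahler form on a compact manifold containing $Y$. Then $-K_M$ is $\pi$-ample, and every curve $E$ in a fiber satisfies
\begin{equation}\label{eq:area}
\int_E\omega(t)=2\pi(T-t)\,c_1(M)\cdot E .
\end{equation}
We use two standard facts, whose maximum principle proofs apply unchanged on orbifolds. The flow exists as long as its class is K\"ahler \cite{TZ}. Under \eqref{eq:class} it satisfies the Schwarz estimate \cite[Lemma 2.1]{SW}
\begin{equation}\label{eq:schwarz}
\omega(t)\ge C^{-1}\pi^*\omega_Y .
\end{equation}

\begin{lemma}\label{lem:classes}
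Let $\pi:M\to Y$ be the contraction of a $K_M$-negative extremal ray, with $\dim Y>0$. If $\mathcal V\subset\Amp(Y)$ is nonempty and open, then so is
\[
\pi^\sharp\mathcal V:=\{\pi^*\beta+Tc_1(M):\ \beta\in\mathcal V,\ T>0\}\cap\Amp(M).
\]
A flow with initial class $2\pi(\pi^*\beta+Tc_1(M))$ in $2\pi\cdot\pi^\sharp\mathcal V$ has maximal time $T$ and satisfies \eqref{eq:class}.
\end{lemma}
\begin{proof}
The set is nonempty because $-K_M$ is $\pi$-ample. It is open because $N^1(M)_\R=\pi^*N^1(Y)_\R\oplus\R c_1(M)$; see \cite[Corollary 3.17]{KM}. The class $\pi^*\beta+(T-t)c_1(M)$ is ample for $0\le t<T$ by convexity, and is not ample for $t=T$. Finally, $\beta$ is a positive combination of very ample classes, so $\omega_Y$ can be taken from a product of projective spaces.
\end{proof}

\subsection{Orbifold K\"ahler--Ricci shrinkers}

For a probability density $u=(2\pi\tau)^{-n}e^{-f}$, Perelman's entropy is
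\[
\mathcal W(\omega,u,\tau)=\int\big[\tau(R+|\partial f|^2)+f-2n\big]u\,dV .
\]
If $-\partial_tu=\Delta u-Ru$ along the flow and $\partial_t\tau=-1$, then
\begin{equation}\label{eq:monotone}
\frac{d}{dt}\mathcal W=\frac\tau2\int\Big|\Ric_g+\nabla^2f-\frac g\tau\Big|^2u\,dV .
\end{equation}
This formula and the no local collapsing theorem \cite{P} hold on compact orbifolds, as does Hamilton's compactness theorem; see \cite{Lu,KL}.

Let $(Z,\omega,h)$ be a complete noncompact orbifold K\"ahler--Ricci shrinker with bounded curvature, normalized by
\begin{equation}\label{eq:shrinker}
\Ric_g+\nabla^2h=g,\qquad \Delta h-|\partial h|^2+h=0 .
\end{equation}
The function $h$ grows quadratically, by the usual second variation argument, and $|\partial h|^2=h+n-R$. Hence $h$ is proper and its critical set is compact. The \emph{soliton field} $\xi=J\nabla h$ is holomorphic and Killing. It vanishes at the singular points and at the minimum of $h$, and the closure of its flow is a compact torus. Near a zero of $\xi$ there are holomorphic orbifold coordinates in which $\nabla h$ generates $z_j\mapsto e^{a_js}z_j$. We call the real numbers $a_j$ the \emph{weights}. By \eqref{eq:shrinker},
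\begin{equation}\label{eq:value}
h=-\sum\nolimits_ja_j\qquad\text{at a zero of }\xi .
\end{equation}

Let $u$ be the probability density proportional to $e^{-h}$. Integrating \eqref{eq:shrinker} gives $\int hu\,dV=0$ and $\int(R+|\partial h|^2)u\,dV=n$. Thus the \emph{Gaussian density} is
\begin{equation}\label{eq:density}
\Theta(Z):=e^{\mathcal W(\omega,u,1)}=(2\pi e)^{-n}\int_Ze^{-h}\,dV .
\end{equation}

\begin{lemma}\label{lem:morse}
Exactly one component $N$ of the critical set of $h$ consists of local minima. The set of points whose backward $\nabla h$-trajectory does not converge to $N$ has empty interior. So does the set of points whose forward trajectory is bounded.
\end{lemma}
\begin{proof}
The function $h$ is Morse--Bott with finitely many critical components, and their stable and unstable sets are complex suborbifolds. Every backward trajectory converges. The basins of the local minima are open and disjoint. The other basins have real codimension at least two, so their union cannot disconnect $Z$. This proves the first two assertions.

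The set of points whose forward trajectory is unbounded is open and nonempty. The same argument therefore shows that $h$ has no local maximum. The last assertion follows.
\end{proof}

\begin{lemma}\label{lem:localization}
If $\xi$ has isolated zeros, then
\[
\Theta(Z)=e^{-n}\sum_{\xi(z)=0}\frac{e^{a_1(z)+\dots+a_n(z)}}{|\Gamma_z|\,a_1(z)\cdots a_n(z)} .
\]
\end{lemma}
\begin{proof}
Apply the Berline--Vergne argument, in its orbifold form \cite{Me}, to the equivariantly closed form $e^{\omega-h}$ on $\{h\le\lambda\}$. Away from the zeros, its top degree part has a primitive built from $e^{-h}$, $\omega$, $\theta=\xi^\flat/|\xi|^2$ and $d\theta$. By Stokes' theorem and \eqref{eq:value}, the zeros contribute the stated terms to \eqref{eq:density}. For large $\lambda$ we have $|\xi|\ge1$ and $|\nabla\xi|\le C$ on $\{h=\lambda\}$. So the outer boundary term is at most $Ce^{-\lambda}\operatorname{Area}\{h=\lambda\}$. This tends to zero along a sequence, by the coarea formula and $\int|\nabla h|e^{-h}dV<\infty$.
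\end{proof}

\section{The Type I model of a fiber}

\subsection{Blow-up at an orbifold point}

The construction below follows \cite{Naber,EMT,MM}. We include it in order to keep track of the local group.

\begin{proposition}\label{prop:blowup}
Assume \eqref{eq:typeI} and \eqref{eq:class}. Let $o\in M$ be a singular point with local group $\Gamma$, and suppose that $F=\pi^{-1}(\pi(o))$ is a curve. There is a sequence $\tau_i\searrow0$ such that $(M,\tau_i^{-1}\omega(T-\tau_i),o)$ converges smoothly, by orbifold embeddings $\psi_i$, to a complete noncompact shrinker $(Z,\omega,h,o)$ with bounded curvature. Moreover:
\begin{enumerate}
\item $\Theta(Z)\le1/|\Gamma|$.
\item There is a compact set $K_0\subset Z$ with $F\subset\psi_i(K_0)$ for large $i$. For any compact $K\subset Z$ and any neighborhood $V$ of $F$, we have $\psi_i(K)\subset V$ for large $i$.
\item If a compact torus acts holomorphically on $M$ and preserves $\omega_0$, then it acts on $(Z,\omega,h)$, and the $\psi_i$ may be chosen equivariant.
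\end{enumerate}
\end{proposition}
\begin{proof}
Set $\tau=T-t$ and fix $t_j\nearrow T$. At time $t_j$ take a Gaussian of very small variance $\sigma_j$ in the distance from $o$. Cut it off, add a tiny positive constant, and normalize it. This gives a smooth positive probability density $u_j$, with $\sigma_j\le T-t_j$, such that
\[
\mathcal W(\omega(t_j),u_j,\sigma_j)\le-\log|\Gamma|+\tfrac1j,\qquad \int d_{t_j}(o,\cdot)\,u_j\,dV\le\sqrt{T-t_j}.
\]
The term $-\log|\Gamma|$ appears because the normalized Gaussian on $\C^n/\Gamma$ is $|\Gamma|$ times the Euclidean one. Extend $u_j$ backward in time by the conjugate heat equation.

Let $d=d_t(o,\cdot)$ and $\phi=\sqrt{d^2+\tau}$. Where $d\ge\sqrt\tau$, \eqref{eq:typeI} and \cite[Lemma 8.3]{P} give $(\partial_t-\Delta)d\ge-C\tau^{-1/2}$ in the barrier sense. Where $d\le\sqrt\tau$, Laplacian comparison and $\partial_td\ge-Cd/\tau$ give $d\,(\partial_t-\Delta)d\ge-C$. Hence $(\partial_t-\Delta)\phi\ge-C\tau^{-1/2}$ everywhere. Integrating against $u_j$ from $t$ to $t_j$, we obtain
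\begin{equation}\label{eq:tight}
\int d_t(o,\cdot)\,u_j(t)\,dV\le C\sqrt{T-t}.
\end{equation}
A subsequence of $u_j$ converges smoothly on compact time intervals to a positive conjugate heat solution $u$ of mass one on $[0,T)$. It satisfies \eqref{eq:tight}. By \eqref{eq:monotone}, the function $\mathcal W(\omega(t),u(t),T-t)$ is nondecreasing and at most $-\log|\Gamma|$. Let $\mathcal W_T$ be its limit.

By \eqref{eq:typeI} and no local collapsing, a sequence of rescaled flows $\tau_i^{-1}\omega(T+\tau_is)$, based at $o$, converges to a complete K\"ahler orbifold flow for $s<0$, with curvature bounded by $C/|s|$. The rescaled densities have mass one. Parabolic estimates therefore bound them and their derivatives on compact time intervals, and a subsequence converges. By \eqref{eq:tight} the limit has mass one, and so it is positive. Since $\mathcal W$ converges, \eqref{eq:monotone} shows that the slice $s=-1$ is a shrinker $Z$, and that the limiting density is proportional to $e^{-h}$. The integrands defining $\mathcal W$ at $s=-1$ are bounded below by $-C$ times the density, and no mass is lost. Fatou's lemma gives $\log\Theta(Z)\le\mathcal W_T\le-\log|\Gamma|$, which is (1).

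By \eqref{eq:schwarz}, the rescaled distance from $o$ to $M\setminus V$ tends to infinity. This gives the second part of (2) and shows that $Z$ is noncompact. By \eqref{eq:area}, the rescaled area of $F$ is constant. The rescaled metrics have bounded geometry. So the monotonicity formula gives a uniform lower bound for the area of $F$ in a unit ball centered on $F$ away from the finitely many singular points. As $F$ is connected, its rescaled diameter is bounded. This proves (2).

In (3), the torus fixes $o$ and preserves every $u_j$. Its Killing fields vanish at $o$ and have fixed weights there, so a subsequence of them converges smoothly. This defines an action on $Z$ preserving $h$. The pulled-back actions converge to it on balls about $o$. Smoothly close actions of a compact group are conjugate by maps close to the identity \cite{GK}, so we may correct the $\psi_i$ to be equivariant.
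\end{proof}

\subsection{The dual graph of the limit}

For the rest of this section we are in the setting of Theorem \ref{obstruction}, and $Z$ is given by Proposition \ref{prop:blowup}. We also write $\rho:\widetilde Z\to Z$ for the minimal resolution.

Let $V$ be the preimage of a small Stein neighborhood of $\pi(F)$. We choose it so that $\widetilde V=\rho^{-1}(V)$ retracts onto $\widetilde F=\rho^{-1}(F)$, the set $V\setminus F$ is smooth, and all other fibers in $V$ are points or smooth curves. By Kawamata--Viehweg vanishing and the rationality of quotient singularities, $R^1(\pi\rho)_*\mathcal O=0$. So $\widetilde F$ is indeed a normal crossing tree of smooth rational curves. It has at least two components, they form a basis of $H_2(\widetilde V;\Z)$, and each has negative square. The intersection form on $\widetilde V$ is negative semidefinite.

\begin{proposition}\label{prop:graph}
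The surface $\widetilde Z$ contains a tree $\widetilde F_\infty$ of smooth rational curves with the same weighted dual graph $G$. It contains all $\rho$-exceptional curves, and every other compact irreducible curve in $\widetilde Z$ is disjoint from it.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:blowup}(2), $\psi_i$ identifies the singular points of $Z$ with those on $F$. In a chart about such a point, the invariant complex structures $\psi_i^*J$ converge smoothly. They therefore admit equivariant holomorphic coordinates which converge smoothly. After a correction tending to the identity, $\psi_i$ is holomorphic on a fixed neighborhood of each singular point. It then lifts to an embedding $\widetilde\psi_i$ between the minimal resolutions. This lift matches the exceptional curves, and $\widetilde\psi_i^*J\to J$ smoothly on compact sets.

Let $D\subset\widetilde Z$ be a compact irreducible curve which is not exceptional. By \eqref{eq:shrinker}, $K_Z\cdot\rho_*D<0$. Since $\rho^*K_Z-K_{\widetilde Z}$ is effective and exceptional, $K_{\widetilde Z}\cdot D<0$. A neighborhood of $D$ embeds in $\widetilde V$, so $D^2\le0$. By adjunction, $D$ is a smooth rational curve with $D^2\in\{-1,0\}$. Its normal bundle has no first cohomology, so $D$ deforms to an embedded $\widetilde\psi_i^*J$-holomorphic sphere for large $i$; compare \cite[Section 2]{CCD}. The image of this sphere is a compact curve in $\widetilde V$, and hence lies in a fiber. We conclude that:
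\begin{itemize}
\item if $D^2=-1$, then $\widetilde\psi_{i*}[D]$ is the class of a component of $\widetilde F$;
\item if $D^2=0$, then $\dim Y=1$ and $\widetilde\psi_{i*}[D]$ is the class of a general fiber. In this class every component of $\widetilde F$ has a positive coefficient.
\end{itemize}

Conversely, let $E$ be a nonexceptional component of $\widetilde F$. The spheres $\widetilde\psi_i^{-1}(E)$ stay in a fixed compact set. Take a K\"ahler form on $\widetilde Z$ whose class is $\rho^*[\omega]$ minus a small effective exceptional divisor. By \eqref{eq:area}, the spheres have bounded area for this form. By Gromov compactness, a subsequence converges to an effective holomorphic cycle $\sum n_jD_j$, with $\sum n_j\widetilde\psi_{i*}[D_j]=[E]$ for large $i$. Each $\widetilde\psi_{i*}[D_j]$ is a basis element or the fiber class. Comparing coefficients, the cycle is a single $(-1)$-curve.

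Let $\widetilde F_\infty$ be the union of these $(-1)$-curves and the exceptional curves. Its intersection matrix is that of $\widetilde F$, so it is a normal crossing tree with graph $G$. Any $(-1)$-curve in $\widetilde Z$ has intersection number $-1$ with some component of $\widetilde F_\infty$, and so equals that component. A curve of square zero has intersection number zero with every component, and so is disjoint from $\widetilde F_\infty$.
\end{proof}

\subsection{The density formula}

\begin{proof}[Proof of Theorem \ref{obstruction}]
The torus generated by $\xi$, and the field $\nabla h$, lift to $\widetilde Z$. They preserve every curve of negative square. By Lemma \ref{lem:morse}, every zero of the lifted field has a positive weight; otherwise a neighborhood of that zero would have bounded forward trajectories.

Suppose that $F_0\subset\widetilde F_\infty$ corresponds to a branch vertex. The field $\xi$ has three zeros on $F_0\simeq\PP^1$, so it vanishes on $F_0$. Its normal weight $c$ is positive.

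Let $F_1$ be a neighbor of $F_0$. The weight along $F_1$ at $F_0\cap F_1$ is $ct_1=c$. Thus $\xi$ has exactly one other zero on $F_1$, and $F_1$ has at most one other neighbor. Inductively, suppose that at $F_{j-1}\cap F_j$ the weights tangent and normal to $F_j$ are $(ct_j,-ct_{j-1})$, with $t_j>0$. Since $F_j^2=-b_j$, the weights at the other zero $z_j\in F_j$ are
\[
\big(-ct_j,\ c(b_jt_j-t_{j-1})\big)=(-ct_j,\ ct_j^+).
\]
Hence $t_j^+>0$, and the induction continues to the next curve, if there is one. It follows that $G$ is a union of chains attached to the vertex $0$. This proves the first assertion.

We claim that $\xi$ has no zeros outside $\widetilde F_\infty$. An open set flows backward into $F_0$, so $\rho(F_0)$ lies in the minimum set $N$ of Lemma \ref{lem:morse}. The set $N$ is a point or a compact curve. A critical point outside $N$ has a negative weight. Following the corresponding coordinate axis backward gives a compact holomorphic curve which joins it to a lower critical point. So every critical point is joined to $\rho(F_0)$ by a connected union of compact curves. The claim now follows from the last assertion of Proposition \ref{prop:graph}.

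The field $\xi/c$ has weights $(0,1)$ along $F_0$, so it generates a circle action of period $2\pi$. Its moment map is $x=(h-\min h)/c$. The numbers $d_v$ and $A_0$ are determined by $G$, so they are the same for $Z$ and $M$. The curve $\rho(F_v)$ has area $2\pi d_v$, and the circle acts on $F_v$ with weight $t_v$. Hence $x(\rho(z_v))=x_v$.

By \eqref{eq:value}, $-\min h$ is the weight of a local generator of $K_Z$ at a general point of $\rho(F_0)$. Its pullback vanishes to order $A_0-1$ along $F_0$, so $-\min h=cA_0$.

By the Duistermaat--Heckman theorem, the push-forward of $dV$ by $x$ is $(2\pi)^2\mathfrak a(x)\,dx$, where $2\pi\mathfrak a(x)$ is the area of the reduced curve. The function $\mathfrak a$ is continuous and piecewise affine, and $\mathfrak a(0)=d_0$. Its slope at a regular value is the degree of the Seifert fibration of that level set. This is a topological quantity, and can be computed from the fixed points below the level in $\widetilde Z$. The fixed curve contributes $b_0$, and a point with weights $(-t,t^+)$ contributes $-1/(tt^+)$; compare \cite{Kar}. Thus
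\[
\mathfrak a(x)=d_0+b_0x-\sum_{v\ne0}\frac{(x-x_v)_+}{t_vt_v^+}.
\]
Substituting in \eqref{eq:density}, we obtain
\[
\Theta(Z)=e^{-2}e^{cA_0}\int_0^\infty e^{-cx}\,\mathfrak a(x)\,dx=e^{-2}W_G(c).
\]
Proposition \ref{prop:blowup}(1) now gives \eqref{eq:obstruction}.
\end{proof}

\section{Type II singularities}

\subsection{Orbifold surfaces}

\begin{proof}[Proof of Theorem \ref{surfaces}]
(1) Let $q\ge7$ be odd and put $r=2q+1$. Take the weighted blow-up of a point of $Y=\PP^2$ with weights $(q,2)$. Its exceptional curve has square $-1/(2q)$ and contains two cyclic quotient points, of orders $q$ and $2$. Blow up a smooth point of this curve. Call the new curve $E$, and call the strict transform of the first curve $B$. Then
\[
B^2=-\frac r{2q},\qquad (K+B)\cdot B=-\frac1q-\frac12 .
\]
On the minimal resolution, the total transform of $B$ is a chain of curves of square at most $-2$, with determinant $2q\cdot|B^2|=r$. Contracting $B$ gives a projective surface $M$ with one cyclic quotient point, of order $r$. The strict transform $F_0$ of $B$ has log discrepancy $A_0=(q+2)/r$, and $-K_M\cdot E=A_0>0$. So $\pi:M\to Y$ is an extremal contraction with exceptional curve $E$.

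The graph $G$ has the branch vertex $F_0$, with $d_0=0$. The branch $E$ has $t=t^+=1$ and $x=A_0$. On the other two branches $x_v=0$. Along a chain, $\sum1/(t_jt_j^+)$ is the reciprocal of the continued fraction $[b_1,\dots,b_l]$. This is the amount by which contracting the chain raises $F_0^2$. So $b_0$ minus the sums over these two branches equals $-B^2$, and
\[
W_G(c)=\frac1{c^2}\Big(\frac r{2q}\,e^{cA_0}-1\Big).
\]
Put $s=cA_0$. Since $r>2q$,
\[
rW_G(c)>\frac{(q+2)^2}{2q}\cdot\frac{e^s-1}{s^2}\ge\frac{81}{14}\Big(\frac1s+\frac12+\frac s6\Big)\ge\frac{81}{14}\Big(\frac12+\frac2{\sqrt6}\Big)>7.6>e^2 .
\]
Thus \eqref{eq:obstruction} fails.

(2) Start with a fiber of $\PP^1\times\PP^1\to\PP^1$. Blow up a point of it and then the resulting node. This gives a chain of squares $(-2,-1,-2)$, with middle curve $P$. Blow up a general point of $P$, obtaining $Q$. Blow up $P\cap Q$, obtaining $H$. Finally blow up a general point of $H$, obtaining $E$.

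Now $P^2=-3$, $E^2=-1$, and the other four components have square $-2$. The curves other than $E$ form a negative definite star with center $P$, whose branches have determinants $2,2,3$. They contract to a dihedral quotient singularity \cite[Section 4.1]{KM}. The resulting projective surface $M$ has a fibration $\pi:M\to Y=\PP^1$ with irreducible fibers, which is a $K_M$-negative extremal contraction. In the graph of the special fiber, both $P$ and $H$ are branch vertices.

In both cases $M$ is rational, so $2\pi\cdot\pi^\sharp\Amp(Y)$ is a nonempty open set of K\"ahler classes by Lemma \ref{lem:classes}. By Theorem \ref{obstruction}, no flow starting in this set is of Type I.
\end{proof}

\subsection{A terminal flip}

We use one of the hypersurface flips of Brown \cite{Brown}. Let $q\ge15$ be odd and $r=2q+1$. Let $\C^*$ act on the coordinates $(x_0,x_1,x_2,y_0,y_1)$ with weights $(r,q,2,-1,-q)$, and set
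\[
\mathcal H=\{x_0y_0=x_1^2-x_2^q\},\qquad X=\big(\mathcal H\setminus\{x_0=x_1=x_2=0\}\big)/\C^*,\qquad Y_0=\mathcal H/\!/\C^* .
\]
The chart $x_0\ne0$ of $X$ is $\C^3/\mu_r$, with coordinates $(x_1,x_2,y_1)$ and weights $(q,2,-q)$. Its origin $o$ is an isolated terminal singularity.

On $x_0=0$, both $x_1$ and $x_2$ are nonzero. Near this locus, put $s=x_1/x_2^{(q-1)/2}$ and
\[
u_0=x_0s^{-r},\qquad v_0=y_0s,\qquad v_1=y_1s^q,\qquad w=x_2s^{-2}.
\]
The equation becomes $u_0v_0=w^{q-1}(1-w)$ with $w\neq0$, and the locus $x_0=0$ is $\{u_0=0,\ w=1\}$. So $X$ is smooth there, with local coordinates $(u_0,v_0,v_1)$. Let $p$ be the origin of these coordinates.

The projective morphism $X\to Y_0$ contracts the irreducible curve
\[
C=\{y_0=y_1=0\}=\{x_1^2=x_2^q\}\subset\PP(r,q,2)
\]
to a point and is an isomorphism elsewhere. The curve $C$ contains $o$ and $p$. By adjunction $-K_X=\mathcal O(2)$, so $-K_X\cdot C=2/r>0$. Thus $X\to Y_0$ is a flipping contraction.

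Let $(\lambda,\mu)\in\TT$ act by $(x_0,\lambda^qx_1,\lambda^2x_2,\lambda^{2q}y_0,\mu y_1)$. The two charts show that the only fixed points in $X$ are $o$ and $p$. The element $(a,b)\in\Lie(\TT)=\R^2$ has weights
\begin{equation}\label{eq:weights}
(qa,\ 2a,\ b)\ \text{ at }o,\qquad(-ra,\ ra,\ qa+b)\ \text{ at }p .
\end{equation}
If $a,b>0$, then $o$ and $p$ are its only zeros in $X$.

Choose an equivariant projective completion of $Y_0$, and resolve its singularities at infinity equivariantly. Call the result $Y$. Gluing $X$ to $Y$ away from the contracted point gives a projective $\TT$-threefold $M_0\supset X$, whose only singular point is $o$. The morphism $\pi:M_0\to Y$ is the extremal contraction of $C$.

\begin{proposition}\label{prop:flip}
Every $\TT$-invariant K\"ahler--Ricci flow on $M_0$ with initial class in $2\pi\cdot\pi^\sharp\Amp(Y)$ has a Type II singularity.
\end{proposition}
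\begin{proof}
Suppose that the flow is of Type I. Let $Z$ be the equivariant limit at $o$ given by Proposition \ref{prop:blowup}. By part (2) of that proposition, compact subsets of $Z$ embed equivariantly in $X$, and large ones cover $C$. Hence $\TT$ has exactly two fixed points on $Z$. We again call them $o$ and $p$, and their weights are given by \eqref{eq:weights}. Since $h$ is invariant, $\xi$ commutes with $\TT$.

\emph{Step 1: $\xi\in\Lie(\TT)$.} Otherwise $\TT$ and $\xi$ generate a three-dimensional torus $\TT'$ of holomorphic isometries, whose fixed points are exactly $o$ and $p$. At each of them, the three characters of $\TT'$ on the tangent space are linearly independent. By Lemma \ref{lem:morse}, $o$ and $p$ are not both strict local minima of $h$. So at one of them, say $z$, there is a $\TT'$-invariant line $L$ on which the weight of $\xi$ is nonpositive.

Consider the two-dimensional subtorus which acts trivially on $L$, and let $D$ be the component through $z$ of its fixed set. Then $D$ is a closed, totally geodesic complex curve, rotationally symmetric about $z$. Suppose $D$ is noncompact. Then $z$ is the only fixed point of the rotation, and along $D$ the field $\nabla h=-J\xi$ vanishes or points toward $z$. This gives $h\le h(z)$ on $D$, which contradicts the properness of $h$. So $D$ is a sphere through $o$ and $p$.

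The characters of $\TT$ on local parameters of $D$ at its two poles must be opposite. Near $o$, the curve $D$ is the quotient of a coordinate axis by $\mu_r$, so the character there is $rqa$, $2ra$ or $rb$. At $p$ it is $-ra$, $ra$ or $qa+b$. No character in the first list is opposite to one in the second. This contradiction shows that $\xi=(a,b)\in\Lie(\TT)$.

\emph{Step 2: $a,b>0$.} The minimum set of $h$ is mapped by $\psi_i$ onto a compact component of the zero set of $(a,b)$ in $X$. Since $Y_0$ is affine, this component is a point or $C$. It is not $C$: vanishing on $C$ forces $a=0$, and then the field vanishes on the surface $\{y_1=0\}\supset C$. So it is an isolated zero, and hence is fixed by $\TT$. It is not $p$, where two of the weights have opposite signs. Thus $o$ is a nondegenerate minimum, and $a,b>0$.

\emph{Step 3: the density.} The zeros of $\xi$ are now exactly $o$ and $p$. By Lemma \ref{lem:localization} and \eqref{eq:weights},
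\[
e^3\,\Theta(Z)=\frac{e^{(q+2)a+b}}{2qr\,a^2b}-\frac{e^{qa+b}}{r^2a^2(qa+b)} .
\]
Put $\alpha=qa$ and $\sigma=\alpha+b$. Using $e^{2a}>1$ and $r>2q$, we find
\[
e^3\,r\,\Theta(Z)>\frac{e^\sigma}{2qa^2}\Big(\frac1b-\frac1\sigma\Big)=\frac q2\cdot\frac{e^\sigma}{\alpha b\sigma}\ge2q\,\frac{e^\sigma}{\sigma^3}\ge\frac{2q}{27}\,e^3 .
\]
Here we used $\alpha b\le\sigma^2/4$, and the fact that $e^\sigma/\sigma^3$ is smallest at $\sigma=3$. Since $q\ge15$, it follows that $\Theta(Z)>1/r$. This contradicts Proposition \ref{prop:blowup}(1).
\end{proof}

\subsection{Proof of the main theorem}

We use two results of Song--Tian, for rational classes on $\mathbb Q$-factorial projective varieties with log terminal singularities.
\begin{itemize}
\item If the limiting class defines a divisorial contraction, the weak flow continues uniquely on the image. It restarts from a current with bounded potential and $L^p$ volume density, for some $p>1$ \cite[Section 5]{ST}.
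\item If the variety is an orbifold, the weak flow from such a current is a smooth orbifold K\"ahler--Ricci flow at all later times before the next singularity \cite[Section 4.3]{ST}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{main}]
A terminal cyclic quotient point can be written as $\frac1m(1,k,m-k)$. Its weighted blow-up with weights $\frac1m(1,k,m-k)$ is a $K$-negative extremal divisorial contraction, of discrepancy $1/m$. The new singular points are terminal cyclic quotient points of orders $k$ and $m-k$ \cite{Kaw,Reid}. Starting at $o$ and repeating this, we obtain
\[
M_N\xrightarrow{\ \varphi_N\ }M_{N-1}\longrightarrow\cdots\xrightarrow{\ \varphi_1\ }M_0
\]
with $M_N$ smooth. These blow-ups are toric over the chart $\C^3/\mu_r$, so they are $\TT$-equivariant. By Lemma \ref{lem:classes}, the set
\[
\mathcal U=\varphi_N^\sharp\cdots\varphi_1^\sharp\,\pi^\sharp\Amp(Y)\subset\Amp(M_N)
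\]
is nonempty and open.

Let $\omega_0$ be $\TT$-invariant, with $[\omega_0]/2\pi\in\mathcal U$ rational. By the definition of $\mathcal U$, the limiting classes at the first $N$ singular times define $\varphi_N,\dots,\varphi_1$, in this order. These times are rational by the rationality theorem. The flow therefore passes through the contractions and becomes a smooth orbifold flow on $M_0$. By uniqueness it is $\TT$-invariant.

Until the next singular time $T$, its class lies in $2\pi\cdot\pi^\sharp\Amp(Y)$. At time $T$ the class is the pullback of an ample class on $Y$. Hence the volume has a positive limit, and $C$ is the only curve whose area tends to zero. Applying Proposition \ref{prop:flip} from any smooth time slice on $M_0$ shows that the singularity at $T$ is of Type II.
\end{proof}

\end{document}
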